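\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\title[Solitary waves on hyperbolic space]{Vanishing speed of solitary waves\\ for the nonlinear Schr\"odinger equation\\ on hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\begin{abstract}
We study the large time behavior of the focusing Schr\"odinger equation on $\HH^n$, $2\leq n\leq 5$, for all energy-subcritical powers and all solutions bounded in $H^1$, with no restriction on size or symmetry. We prove that negative curvature slows down every nonlinear structure. The solution concentrates near a bounded number of points whose mean speed tends to zero, and outside a ball of radius $o(t)$ it is asymptotic in $H^1$ to a linear solution. In particular, in contrast with the Euclidean case, no solitary wave can travel along a geodesic at a constant nonzero speed. The main step is a rigidity theorem: a solution which moves at positive speed and does not radiate is zero.
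\end{abstract}
\maketitle

\section{Introduction}

On a complete noncompact Riemannian manifold with Laplace-Beltrami operator $\Delta$, the focusing Schr\"odinger equation
$$(S)\qquad i\partial_t u+\Delta u+|u|^{p-1}u=0$$
describes a competition between dispersion and concentration. When the two effects are balanced one finds standing waves $e^{i\omega t}Q(x)$. On $\RR^n$ these waves can be set in motion: for every velocity $v$,
\begin{equation}\label{gal}
e^{i(\omega t+v\cdot x/2-|v|^2t/4)}\,Q(x-vt)
\end{equation}
is again a solution. There are also solutions made of several such waves with different velocities (\cite{MM2}), and general bounded solutions are expected to split into moving waves and linear radiation.

The equation on hyperbolic space $\HH^n$ was studied by Banica (\cite{Ba}), who asked whether negative curvature makes the dynamics more stable. For the linear and the defocusing equations the answer is positive. The dispersion is stronger (\cite{Ba}, \cite{AP}, \cite{IS}), and the defocusing equation scatters in $H^1$ for all powers up to the energy-critical one (\cite{BCS}, \cite{IS}, \cite{IPS}, \cite{ZZZ}).

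For large solutions of the focusing equation the known results resemble the Euclidean ones. Blow-up occurs from the same critical power (\cite{Ba}), and ground states exist (\cite{MS}, \cite{CM}). Below the ground states, Banica and Duyckaerts proved a dichotomy between scattering and blow-up, for radial data, $n=2,3$ and $p\geq 1+\frac4n$ (\cite{BD}). To our knowledge there is no description of general solutions above this threshold, and it was not known whether (\ref{gal}) has an analogue. The variational construction of travelling waves on manifolds uses a bounded Killing field (\cite{Mu}), and $\HH^n$ has none but zero.

In this article we show that the curvature has a strong effect on all large bounded solutions: only linear radiation can escape at positive speed.\\

Throughout the article,
$$2\leq n\leq 5,\qquad 1<p<1+\frac4{n-2}\quad(1<p<\infty\mbox{ if }n=2).$$
We denote by $0$ an origin in $\HH^n$, by $d$ the distance, and by $d_H$ the Hausdorff distance between sets. Function spaces are taken on $\HH^n$ unless another domain is indicated.

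\begin{theorem}\label{main}
Let $u\in C([0,\infty);H^1)$ be a solution of $(S)$ on $\HH^n$ such that $\|u(t)\|_{H^1}\leq M$ for all $t\geq0$.

i) There are nonempty sets $X(t)\subset\HH^n$, of at most $J=J(n,p,M)$ points, such that
\begin{equation}\label{conc}
\lim_{R\to\infty}\ \limsup_{t\to\infty}\int_{d(x,X(t))>R}|u(t,x)|^{p+1}\,dx=0,
\end{equation}
and whose mean speed tends to zero: for every $\delta>0$ there is $T_\delta$ such that
\begin{equation}\label{speed}
d_H\big(X(t),X(t+\tau)\big)\leq\delta\tau\qquad\mbox{for all }t,\tau\geq T_\delta.
\end{equation}
In particular $X(t)$ is contained in a ball centered at $0$ of radius $o(t)$.

ii) There is $u_+\in H^1$ such that, for every $\delta>0$,
$$\lim_{t\to\infty}\big\|u(t)-e^{it\Delta}u_+\big\|_{H^1(\{d(0,x)>\delta t\})}=0.$$
\end{theorem}

For $p<1+\frac4n$, the conservation laws and the Gagliardo-Nirenberg inequality bound every solution in $H^1$ (\cite{Ba}). The theorem then applies to all initial data in $H^1$.

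\begin{corollary}\label{cor}
Let $u\neq0$ be a solution on $[0,\infty)$, and let $g(t)$ be isometries of $\HH^n$ such that $\{u(t,g(t)\,\cdot),\ t\geq0\}$ is relatively compact in $H^1$. Then $d(0,g(t)0)=o(t)$.

In particular, if $g(t)$ is a group of translations or of screw motions along a geodesic, with nonzero speed, then $(S)$ has no nonzero solution of the form $e^{i\omega t}\phi(g(t)^{-1}x)$ with $\phi\in H^1$.
\end{corollary}

\begin{remark}\rm
The corollary also excludes travelling waves whose shape oscillates. Theorem \ref{main} excludes multi-solitons in which one of the waves has a nonzero asymptotic speed, whatever radiation accompanies them. No stability or spectral assumption is made.
\end{remark}

\begin{remark}\rm
On $\RR^n$, Tao proved for $n\geq5$ and intercritical powers that bounded solutions are asymptotic to a linear wave plus finitely many translates of functions from a compact set (\cite{Tao}). Liu and Soffer obtained a decomposition into a free wave and a weakly localized part for radial solutions on $\RR^3$ (\cite{LS}). Hassell, Jia and Wu conjectured scattering away from finitely many velocities, and proved it on $\RR^3$, for a class of nonlinearities, assuming that the solution is small there (\cite{HJW}; see \cite{Ji} for higher dimensions). Theorem \ref{main} shows that on $\HH^n$ the only exceptional velocity is zero. This is false on $\RR^n$, by (\ref{gal}).
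\end{remark}

Both statements rest on the following rigidity theorem. We call a solution $U$, defined on $\RR$ and bounded in $H^1$, \emph{nonradiative} if $e^{-it\Delta}U(t)$ tends weakly to zero as $t\to\pm\infty$.

\begin{theorem}\label{rigid}
Let $U$ be a nonradiative solution. Assume that there are a geodesic $\gamma$, parametrized by arclength, and $v>0$ such that
\begin{equation}\label{hyp}
\lim_{|t|\to\infty}\int_{d(x,\gamma(vt))\geq v|t|/3}|U(t,x)|^{p+1}\,dx=0.
\end{equation}
Then $U=0$.
\end{theorem}

The proof uses the fact that a geodesic of $\HH^n$ moves away from suitable half-spaces at a linear rate \emph{in both directions}. In such a half-space the potential $|U|^{p-1}$ decays exponentially as $t\to\pm\infty$. This permits an analytic continuation in the frequency, which forces $U$ to vanish there. We borrow from Kenig, Ponce and Vega (\cite{KPV}) the use of linear exponential weights with a splitting according to the sign of the frequency. The conclusion is analogous to the absence of bound states in a constant electric field (\cite{AH}). For uniqueness results of Hardy type in negative curvature, see \cite{MSZ}.

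The reduction of large time dynamics to a Liouville theorem for limit solutions goes back to Martel and Merle (\cite{MM1}). Our use of the two Duhamel formulas follows Tao (\cite{Tao}). Since nothing is known a priori about the motion of the concentration points, we produce a limit solution satisfying (\ref{hyp}) by the subadditive ergodic theorem.

\begin{remark}\rm
We do not prove that the slow part of the solution is a sum of standing waves, nor that it stays in a bounded region. Motion along a horocycle, whose displacement is logarithmic in time, is not excluded. The restriction $n\leq5$ is used only in Lemma \ref{reg}, to show that nonradiative solutions are bounded and continuous.
\end{remark}

The plan is the following. Section 2 introduces the coordinates and the linear estimates. Section 3 is devoted to nonradiative solutions, and Theorem \ref{rigid} is proved in Section 4. In Section 5 we obtain the first point of Theorem \ref{main} and Corollary \ref{cor}, and in Section 6 the second point. Appendix A contains the proof of the linear estimates.

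\section{Hyperbolic space}

\subsection{Coordinates along a geodesic}

We realize $\HH^n$ as the set of $x\in\RR^{n+1}$ with $x_0>0$ and $[x,x]=1$, where $[x,x']=x_0x_0'-\dots-x_nx_n'$. Then $\cosh d(x,x')=[x,x']$. If $x$ and $x'$ are at distances $r$ and $r'$ from $0$, and are seen from $0$ under the angle $\vartheta$, then
\begin{equation}\label{cos}
\cosh d(x,x')=\cosh(r-r')+2\sinh r\,\sinh r'\,\sin^2\frac\vartheta2 .
\end{equation}

Given an oriented geodesic $\ell$ and a point on it, we can write, after an isometry,
$$x=(\cosh|y|\cosh z,\ \cosh|y|\sinh z,\ \sinh|y|\,\omega),\qquad z\in\RR,\quad y\in\HH^{n-1}.$$
Here $(|y|,\omega)$ are the polar coordinates of $y$, and $\ell=\{|y|=0\}$. The set $\{z=0\}$ is the totally geodesic hypersurface orthogonal to $\ell$ at the given point. The metric is $\cosh^2|y|\,dz^2+dy^2$ and the volume element is $\cosh|y|\,dz\,dy$. We have
$$\cosh d\big((z,y),(0,y')\big)\geq\cosh|y|\,\cosh|y'|\,(\cosh z-1),$$
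so for every $z_0>0$ there is $C$ such that
\begin{equation}\label{diverge}
d\big((z,y),(0,y')\big)\geq z+|y|+|y'|-C\qquad\mbox{for }z\geq z_0.
\end{equation}

Let
$$\rho=\frac{n-1}2,\qquad L=-\Delta-\rho^2,\qquad S(t)=e^{-itL}.$$
The operator $L$ is nonnegative and has no eigenvalues. In the above coordinates,
\begin{equation}\label{sep}
L=-\frac1{\cosh^2|y|}\,\partial_z^2+A,
\end{equation}
where $A$ is the self-adjoint operator on $\mathcal H=L^2(\HH^{n-1},\cosh|y|\,dy)$ given by the quadratic form $\int(|\nabla_yf|^2-\rho^2|f|^2)\cosh|y|\,dy$.

\subsection{The linear flow}

We set
$$q=p+1,\qquad \alpha=n\Big(\frac12-\frac1q\Big)\in(0,1),\qquad F(u)=|u|^{p-1}u.$$
Replacing $u$ by $e^{i\rho^2t}u$, we write from now on the equation as
$$i\partial_tu-Lu+F(u)=0.$$

We use two results of Anker and Pierfelice (\cite{AP}, Section 3). First, for $2<r,\tilde r\leq\infty$,
\begin{equation}\label{AP}
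\|S(t)\|_{L^{\tilde r'}\to L^r}\leq C\begin{cases}|t|^{-n\max\{\frac12-\frac1r,\frac12-\frac1{\tilde r}\}}&\mbox{if }0<|t|<1,\\ |t|^{-3/2}&\mbox{if }|t|\geq1.\end{cases}
\end{equation}
Second, the Strichartz estimates, homogeneous and inhomogeneous, hold globally in time in $L^\infty_tL^2$ and in $L^m_tL^q$ for $2\leq m\leq2/\alpha$.

Fix an even function $\beta\in C_0^\infty(-2,2)$, with $0\leq\beta\leq1$ and $\beta=1$ on $[-1,1]$, and let $P_\Lambda=\beta(\sqrt L/\Lambda)$. The following complements are proved in Appendix A.

\begin{prop}\label{lin}
i) There are $a>0$ and $C$ such that, for every bounded real $1$-Lipschitz function $\varphi$,
\begin{equation}\label{weighted}
\|e^{a\varphi}S(t)e^{-a\varphi}\|_{L^{q'}\to L^q}\leq K(t):=C\min\big(|t|^{-\alpha},|t|^{-3/2}\big).
\end{equation}

ii) The map $t\mapsto S(t)$ is smooth on $\RR\setminus\{0\}$ with values in the bounded operators from $L^{q'}$ to $L^q$. For $j=1,2$ and some $N_0$,
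\begin{equation}\label{deriv}
\|L^jS(t)\|_{L^{q'}\to L^q}=\|\partial_t^jS(t)\|_{L^{q'}\to L^q}\leq C|t|^{-\frac32-j}\big(1+|t|^{-N_0}\big).
\end{equation}

iii) If the sets $E,E'$ are at distance at least $D\geq1$, and $|t|\leq D/(32\Lambda)$, then
\begin{equation}\label{offdiag}
\|1_EP_\Lambda S(t)1_{E'}\|_{L^{q'}\to L^2}\leq C_\Lambda D^{-2}.
\end{equation}
\end{prop}

The essential point is that $K\in L^1(\RR)$. We fix $\eps_0>0$ by
$$\eps_0^{p-1}\|K\|_{L^1}=\frac12.$$

\section{The nonradiative solutions}

\subsection{Compactness}

From now on $M$ is fixed, and constants may depend on $n,p,M$. By a solution we mean a solution in the sense of distributions which is continuous with values in $L^q$ and bounded by $M$ in $H^1$. The letter $u$ denotes the solution of Theorem \ref{main}.

On the ball of radius $M$ of $H^1$ we have
\begin{equation}\label{lip}
\|F(f)-F(g)\|_{q'}\leq C\|f-g\|_q.
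\end{equation}
Since $L^{q'}\subset H^{-1}$, solutions have time derivatives bounded in $H^{-1}$. By interpolation they are uniformly H\"older continuous in time with values in $L^2\cap L^q$. They satisfy Duhamel's formula, whose integral converges absolutely in $L^q$. This formula, (\ref{lip}) and the integrability of $K$ show that a solution which vanishes at one time vanishes identically.

The function $S(-t)u(t)=u(0)+i\int_0^tS(-s)F(u(s))\,ds$ is bounded in $H^1$, and the integral converges in $L^q$ as $t\to\infty$. Hence $S(-t)u(t)$ has a weak limit $u_+$ in $H^1$, and
\begin{equation}\label{duh}
\begin{aligned}
u(t)&=S(t)u(0)+i\int_0^tS(t-s)F(u(s))\,ds\\
&=S(t)u_+-i\int_t^\infty S(t-s)F(u(s))\,ds.
\end{aligned}
\end{equation}
In the same way, a solution $U$ on $\RR$ is nonradiative if and only if, for all $t$,
\begin{equation}\label{nonrad}
U(t)=i\int_{-\infty}^tS(t-s)F(U(s))\,ds=-i\int_t^\infty S(t-s)F(U(s))\,ds.
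\end{equation}
We denote by $\NN$ the set of these solutions, with the topology of convergence in $L^q_{loc}$, locally uniformly in time. It is invariant under time translations and isometries.

\begin{lemma}\label{comp}
The set $\NN$ is compact. If $t_l\to\infty$ and $g_l$ are isometries, a subsequence of $u(t_l+\cdot\,,g_l\,\cdot)$ converges in the same topology to an element of $\NN$.
\end{lemma}

\begin{proof}
In both cases the theorems of Rellich and Ascoli give a subsequence converging to a solution $U$. At each time the nonlinear terms converge weakly in $L^{q'}$. We can therefore pass to the limit in (\ref{nonrad}) or (\ref{duh}), tested against a function in $L^{q'}$, by dominated convergence. The linear terms of (\ref{duh}) disappear, because $\|S(t)f\|_q\to0$ as $t\to\infty$ for all $f\in H^1$, by (\ref{AP}) and density.
\end{proof}

\subsection{The concentration sets}

Let $\nu_f(x)=\|f\|_{L^q(B(x,1))}$. Cover a set $E$ by unit balls centered in $E$ with bounded overlap, and apply the Sobolev inequality on each ball. This gives
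\begin{equation}\label{local}
\|f\|_{L^q(E)}^q\leq C\,\big(\sup_E\nu_f\big)^{q-2}\,\|f\|_{H^1}^2.
\end{equation}

\begin{lemma}\label{lower}
There is $\eta>0$ such that $\sup\nu_{U(t)}>\eta$ for all nonzero $U\in\NN$ and all $t$.
\end{lemma}

\begin{proof}
Suppose that $U\in\NN$ satisfies $\|U(t)\|_q\leq\eps_0$ on a half-line. By the appropriate formula in (\ref{nonrad}), the supremum of $\|U(t)\|_q$ on this half-line is at most half of itself. So $U=0$.

If the lemma is false, (\ref{local}) gives nonzero $U_l\in\NN$ with $\|U_l(0)\|_q\to0$. By the previous observation there is a first time $t_l>0$ at which $\|U_l(t_l)\|_q=\eps_0$. By (\ref{local}) there are isometries $g_l$ with $\nu_{U_l(t_l)}(g_l0)\geq c>0$. Along a subsequence, $U_l(t_l+\cdot\,,g_l\,\cdot)$ converges to a nonzero $U\in\NN$, and $t_l\to t_*\in[0,\infty]$. If $t_*<\infty$, then $U(-t_*)=0$. If $t_*=\infty$, then $\|U(t)\|_q\leq\eps_0$ for $t\leq0$. Both cases give $U=0$, a contradiction.
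\end{proof}

For a solution $f$ we define the compact sets
$$Z_f(t)=\{x\in\HH^n,\ \nu_{f(t)}(x)\geq\eta\}.$$
By (\ref{local}) we can fix $\eta$ so small that, for all solutions,
\begin{equation}\label{small}
\|f(t)\|_{L^q(\HH^n\setminus Z_f(t))}\leq\eps_0.
\end{equation}

\begin{lemma}\label{chain}
For every $\eta'>0$ there are $R(\eta')$ and $T(\eta')\geq1$ with the following property. Let $f\in\NN$ and $t\in\RR$, or let $f=u$ and $t\geq T(\eta')$. If $\nu_{f(t)}(x)\geq\eta'$ and $|\tau|\leq1$, then $Z_f(t+\tau)$ contains a point at distance at most $R(\eta')$ from $x$.
\end{lemma}

\begin{proof}
Otherwise we take counterexamples with $R,T\to\infty$ and translate $(t,x)$ to $(0,0)$. Lemma \ref{comp} gives $U\in\NN$ and $\tau\in[-1,1]$ such that $\nu_{U(0)}(0)\geq\eta'$, while $\nu_{U(\tau)}\leq\eta$ everywhere. This contradicts Lemma \ref{lower}.
\end{proof}

Taking $\tau=0$ and using (\ref{local}), we get for the same $f$ and $t$
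\begin{equation}\label{outside}
\|f(t)\|_{L^q(\{d(x,Z_f(t))>R(\eta')\})}\leq C\eta'^{\,1-\frac2q},
\end{equation}
with the convention $d(x,\emptyset)=\infty$.

\subsection{Regularity and decay}

Since $n\leq5$, we can fix an exponent $r$ with
$$\max\Big(2,\frac n2\Big)<r<\frac{2n}{n-2}.$$

\begin{lemma}\label{reg}
For all $U\in\NN$, $t$ and $x$, we have $\|U(t)\|_{W^{2,r}(B(x,1))}\leq C$. In particular $U(t)$ is bounded and continuous.
\end{lemma}

\begin{proof}
Write the first formula of (\ref{nonrad}) as $U=(K_1+K_2)*F(U)$, the convolution being in time, with
$$K_1(s)=i1_{s>0}\,\beta(s/\eps)S(s),\qquad K_2(s)=i1_{s>0}\,(1-\beta(s/\eps))S(s).$$
As operators from $L^{q'}$ to $L^q$, the kernel $K_1$ has $L^1$ norm $O(\eps^{1-\alpha})$, and $K_2'$ is integrable by (\ref{deriv}). So the finite quantity $\omega(\tau)=\sup_t\|U(t+\tau)-U(t)\|_q$ satisfies, by (\ref{lip}),
$$\omega(\tau)\leq C\eps^{1-\alpha}\omega(\tau)+C_\eps|\tau|.$$
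Choosing $\eps$ small, we find that $U$ is Lipschitz in time with values in $L^q$. Hence $F(U)$ is Lipschitz with values in $L^{q'}$. By (\ref{AP}), $\|S(t)\|_{L^{q'}\to L^r}$ is integrable, so (\ref{nonrad}) shows that $U$ is Lipschitz with values in $L^r$. Therefore, at every time,
$$-\Delta U=F(U)+f,\qquad f=\rho^2U+i\partial_tU,\qquad\|f\|_r\leq C.$$

We conclude by the usual elliptic iteration. Suppose that $U(t)$ is bounded in $L^m$ on all unit balls, for some $m\geq q$. Then it is bounded in $W^{2,\min(m/p,\,r)}$ on all unit balls. If $m/p<n/2$, the Sobolev inequality decreases $1/m$ by
$$\frac2n-\frac{p-1}m\geq\frac2n-\frac{p-1}q>0.$$
After finitely many steps $U(t)$ is bounded in $L^\infty$, and then in $W^{2,r}$ on unit balls.
\end{proof}

The next lemma shows that $U$ decays exponentially away from its future concentration points, and also away from its past ones. Let
$$Z^+(t)=\bigcup_{s\geq t}Z_U(s),\qquad Z^-(t)=\bigcup_{s\leq t}Z_U(s).$$

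\begin{lemma}\label{decay}
There are $c,C>0$ such that, for all nonzero $U\in\NN$ and for both signs,
$$\|U(t)\|_{L^\infty(B(x,1))}+\|\nabla U(t)\|_{L^2(B(x,1))}\leq Ce^{-c\,d(x,Z^\pm(t))}.$$
\end{lemma}

\begin{proof}
We treat $Z^+$, the other case being symmetric. The function $\varphi(t,x)=\min\big(N,d(x,Z^+(t))\big)$ is $1$-Lipschitz in $x$, nondecreasing in $t$, and zero on $Z_U(t)$. Let $Y=\sup_t\|e^{a\varphi(t)}U(t)\|_q$, which is finite. Separating $Z_U(s)$ from its complement and using (\ref{small}), we have for $s\geq t$
$$\|e^{a\varphi(t)}F(U(s))\|_{q'}\leq\|e^{a\varphi(s)}F(U(s))\|_{q'}\leq C+\eps_0^{p-1}Y.$$
The second formula of (\ref{nonrad}) and (\ref{weighted}) give $Y\leq C+Y/2$. Letting $N\to\infty$, we obtain $\nu_{U(t)}(x)\leq Ce^{-a\,d(x,Z^+(t))}$. It remains to interpolate, on $B(x,1)$, between this bound and Lemma \ref{reg}.
\end{proof}

\section{The rigidity theorem}

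\subsection{The Euclidean case}

On $\RR^n$ the waves (\ref{gal}) are nonradiative and satisfy (\ref{hyp}), so Theorem \ref{rigid} fails. The geometric reason is that a straight line either enters a given half-space or stays at constant distance from it. In no half-space does the potential created by the wave decay both as $t\to+\infty$ and as $t\to-\infty$. On $\HH^n$, the inequality (\ref{diverge}) provides such half-spaces. The next lemma shows how this decay is used.

\subsection{A weighted estimate}

We work in the coordinates $(z,y)$ of \S2.1.

\begin{lemma}\label{carleman}
Let $b,c>0$. Let $G$ vanish for $z<0$ and satisfy
$$\int_\RR e^{c|t|}\|e^{bz}G(t)\|_2\,dt<\infty.$$
Let $W\in C(\RR;L^2)$ solve $i\partial_tW-LW=G$, with $\|W(t)\|_2\to0$ as $t\to\pm\infty$. Then
$$\sup_t\|e^{bz}W(t)\|_2\leq\int_\RR\|e^{bz}G(t)\|_2\,dt.$$
\end{lemma}

It is important that no weighted bound on $W$ is assumed, and that the constant does not depend on $b$.

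\begin{proof}
Let $\widehat f(\xi)=(2\pi)^{-1/2}\int e^{-i\xi z}f(z,\cdot)\,dz$ be the Fourier transform in $z$, with values in $\mathcal H$. By (\ref{sep}) it transforms $L$ into
$$H_\xi=A+\frac{\xi^2}{\cosh^2|y|}.$$
For complex $\xi$ this is a bounded perturbation of $A$. By the Dyson expansion, $e^{-itH_\xi}$ is an entire function of $\xi$. Moreover
$$\frac d{dt}\|e^{-itH_\xi}f\|_{\mathcal H}^2=2\im(\xi^2)\,\Big\|\frac{e^{-itH_\xi}f}{\cosh|y|}\Big\|_{\mathcal H}^2,$$
so that
\begin{equation}\label{semigroup}
\|e^{-itH_\xi}\|\leq\exp\big(\max(0,\,t\im(\xi^2))\big).
\end{equation}

In the strip $\Sigma=\{-1<\im\xi<b\}$, the function $\widehat G(s,\xi)$ is holomorphic, and
$$\|\widehat G(s,\xi)\|_{\mathcal H}\leq(b-\im\xi)^{-1/2}\|e^{bz}G(s)\|_2.$$
Fix $t$ and define
$$\Phi^-(\xi)=-i\int_{-\infty}^te^{-i(t-s)H_\xi}\widehat G(s,\xi)\,ds,\qquad
\Phi^+(\xi)=i\int_t^\infty e^{-i(t-s)H_\xi}\widehat G(s,\xi)\,ds.$$
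By (\ref{semigroup}) and the decay of $G$ in time, $\Phi^-$ is holomorphic in $\Sigma\cap\{\im(\xi^2)<c\}$ and $\Phi^+$ is holomorphic in $\Sigma\cap\{\im(\xi^2)>-c\}$.

Since $W$ tends to zero at both ends, Duhamel's formula gives
$$\Phi^-(\xi)=\widehat W(t,\xi)=\Phi^+(\xi)\qquad\mbox{for almost every real }\xi.$$
The intersection of the two domains is $\Sigma\cap\{|\im(\xi^2)|<c\}$. It contains the real axis, and it is connected because it is star-shaped with respect to $0$. Hence $\Phi^-$ and $\Phi^+$ agree there, and together they define a holomorphic function $\Phi$ on the whole of $\Sigma$.

We estimate $\Phi$ by using $\Phi^-$ where $\im(\xi^2)\leq0$ and $\Phi^+$ where $\im(\xi^2)\geq0$. In both cases the propagator in the integral is a contraction, so
$$\|\Phi(\xi)\|_{\mathcal H}\leq\int_\RR\|\widehat G(s,\xi)\|_{\mathcal H}\,ds.$$
For $-1<b'<b$, Minkowski's inequality and Plancherel's formula give
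$$\|\Phi(\cdot+ib')\|_{L^2(\RR;\mathcal H)}\leq\int_\RR\|e^{b'z}G(s)\|_2\,ds\leq\int_\RR\|e^{bz}G(s)\|_2\,ds.$$
By the Paley-Wiener theorem for a strip, $\Phi(\cdot+ib')$ is the Fourier transform of $e^{b'z}W(t)$. We let $b'\to b$ and apply Fatou's lemma.
\end{proof}

\subsection{Proof of Theorem \ref{rigid}}

Suppose that $U\neq0$. In this proof the constants may depend on $U$ and on the choices made below. By (\ref{hyp}), and by the continuity of $U$ in $L^q$ for bounded times,
$$Z_U(t)\subset B\big(\gamma(vt),\,v|t|/2+C\big)\qquad\mbox{for all }t.$$

Let $x_0$ be a point which is not on $\gamma$. Take for $\ell$ the geodesic through $x_0$ which meets $\gamma$ orthogonally, at a point $\gamma(\tau_0)$. In the associated coordinates, $\gamma(\tau)$ has $z=0$ and $|y|=|\tau-\tau_0|$, while $x_0$ has $z=3z_0$ for some $z_0>0$. We shall prove that $U$ vanishes for $z\geq2z_0$. As $x_0$ is arbitrary, this gives the theorem.\\

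\underline{Step 1: decay in the half-space.}
Let $x=(z,y)$ with $z\geq z_0$. By (\ref{diverge}),
$$d(x,Z_U(s))\geq z+|y|+v|s|/2-C\qquad\mbox{for all }s.$$
We apply Lemma \ref{decay}, with $Z^+(t)$ if $t\geq0$ and with $Z^-(t)$ if $t\leq0$. For some $c>0$, which we decrease when necessary, the potential $V=|U|^{p-1}$ and $U$ satisfy
\begin{equation}\label{half}
V(t,x)+\|U(t)\|_{H^1(B(x,1))}\leq Ce^{-c(|t|+z+|y|)}\qquad\mbox{for }z\geq z_0.
\end{equation}

Let $\chi(z)$ be smooth, equal to $0$ for $z\leq z_0$ and to $1$ for $z\geq2z_0$. Then $W=\chi U$ solves
$$i\partial_tW-LW=G:=-VW+[\Delta,\chi]U.$$
Let $\Pi=\{z_0\leq z\leq2z_0\}$. Since $|\partial_zf|\leq\cosh|y|\,|\nabla f|$,
\begin{equation}\label{commut}
\big|[\Delta,\chi]f\big|=\frac{|2\chi'\partial_zf+\chi''f|}{\cosh^2|y|}\leq C\,1_\Pi\,e^{-|y|}\big(|f|+|\nabla f|\big).
\end{equation}
The part of $[\Delta,\chi]U(t)$ where $|y|\geq\kappa|t|$ is thus $O(e^{-\kappa|t|})$ in $L^2$. The rest of $\Pi$ is covered by $O(e^{(n-1)\kappa|t|})$ unit balls centered in $\Pi$, on which we use (\ref{half}). Taking $\kappa$ small, we get
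\begin{equation}\label{commU}
\|[\Delta,\chi]U(t)\|_2\leq Ce^{-c|t|}.
\end{equation}

\underline{Step 2: $\|W(t)\|_2\to0$ as $t\to\pm\infty$.}
By Step 1, $G\in L^1(\RR;L^2)$. So $S(-t)W(t)$ has strong limits in $L^2$ as $t\to\pm\infty$, and it suffices to show that it tends weakly to zero.

Let $f\in C_0^\infty$. The function $1_\Pi e^{-|y|}$ belongs to $L^{n+1}$. With $m=\frac{2(n+1)}{n-1}$, it follows from (\ref{commut}), H\"older's inequality and (\ref{AP}) that, for $|t|\geq1$,
$$\|[\Delta,\chi]S(t)f\|_2\leq C\|S(t)f\|_{W^{1,m}}\leq C\|S(t)(1-\Delta)f\|_m\leq C_f|t|^{-3/2}.$$
Thus $S(-t)\chi S(t)f$ has an integrable derivative, and converges strongly in $L^2$ as $t\to\pm\infty$. Since $U$ is nonradiative,
$$\langle S(-t)W(t),f\rangle=\langle S(-t)U(t),\,S(-t)\chi S(t)f\rangle\longrightarrow0.$$

\underline{Step 3: all exponential weights.}
Let $N(b)=\sup_t\|e^{bz}W(t)\|_2$. We have $N(0)\leq M$. If $N(b)<\infty$, then (\ref{half}) and (\ref{commU}) give
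$$\|e^{(b+c)z}G(t)\|_2\leq C_b\,e^{-c|t|},$$
and Lemma \ref{carleman} shows that $N(b+c)<\infty$. Therefore $N(b)$ is finite for all $b\geq0$, and the lemma applies for all $b>0$.\\

\underline{Step 4: vanishing.}
For $z_1\geq2z_0$ let
$$\theta(z_1)=\int_\RR\ \sup_{z\geq z_1,\ y}V(t,z,y)\,dt.$$
The function $V(t)$ is continuous and satisfies (\ref{half}), so it is uniformly continuous in the variables $(z,y)$ on $\{z\geq z_0\}$. By dominated convergence, $\theta$ is continuous and tends to zero at infinity.

In Lemma \ref{carleman} we separate the regions $z\geq z_1$ and $z<z_1$, and obtain
$$N(b)\leq\theta(z_1)N(b)+Ce^{bz_1},$$
with $C$ independent of $b$. If $\theta(z_1)\leq\frac12$, then $N(b)\leq2Ce^{bz_1}$ for all $b>0$. Letting $b\to\infty$, we see that $U=0$ for $z>z_1$, so that $\theta(z_1)=0$.

Thus the continuous function $\theta$ tends to zero and takes no value in $(0,\frac12]$. It is identically zero on $[2z_0,\infty)$, and Theorem \ref{rigid} is proved.\qed

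\section{The speed of the concentration points}

\subsection{Chains of concentration points}

Let $R=R(\eta)$ be given by Lemma \ref{chain}. Let $\CC$ be the set of pairs $\omega=(U,(g_j)_{j\in\mathbb Z})$, where $U\in\NN$ and the $g_j$ are isometries such that the points $x_j=g_j0$ satisfy
$$g_0=\mathrm{Id},\qquad x_j\in Z_U(j),\qquad d(x_j,x_{j+1})\leq R.$$
Each $g_j$ varies in a compact set and the conditions are closed. By Lemma \ref{comp}, $\CC$ is a compact metrizable space, possibly empty. The shift
$$\Theta\omega=\big(U(\cdot+1,g_1\,\cdot),\ (g_1^{-1}g_{j+1})_j\big)$$
is a homeomorphism of $\CC$. The continuous functions $d_m(\omega)=d(0,x_m)$, $m\geq1$, satisfy
$$0\leq d_m\leq mR,\qquad d_{m+l}\leq d_m+d_l\circ\Theta^m.$$

\begin{prop}\label{drift}
For every $\delta>0$ there is $m\geq1$ such that $d_m<\delta m$ on $\CC$.
\end{prop}

\begin{proof}
Suppose that for every $N$ there is $\omega_N\in\CC$ with $d_N(\omega_N)\geq\delta N$. We shall find a nonzero solution satisfying the assumptions of Theorem \ref{rigid}. The first and third steps below are classical arguments (see \cite{Sc} and \cite{Ka}).\\

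\underline{Step 1: an invariant measure with positive drift.}
Let $\mu$ be a weak limit point of the measures $\frac1N\sum_{j=0}^{N-1}\delta_{\Theta^j\omega_N}$. It is a $\Theta$-invariant probability measure. We cut $[0,N]$ into blocks of length $m$ and average over the $m$ possible starting points. This gives
$$d_N\leq\frac1m\sum_{j=0}^{N-1}d_m\circ\Theta^j+2mR,$$
and therefore $\int d_m\,d\mu\geq\delta m$ for all $m$. By Kingman's theorem (\cite{Ki}), $d_m/m$ converges almost everywhere and in $L^1(\mu)$ to an invariant function $v$. Since $\int v\,d\mu\geq\delta$, we have $v>0$ on a set of positive measure.

Next, $d(0,x_{-m})=d_m(\Theta^{-m}\omega)$ and $d(x_{-m},x_m)=d_{2m}(\Theta^{-m}\omega)$. By the invariance of $\mu$ and $v$,
\begin{equation}\label{twosided}
\frac{d(0,x_{-m})}m\to v,\qquad\frac{d(x_{-m},x_m)}{2m}\to v\qquad\mbox{in }L^1(\mu).
\end{equation}
The first convergence also holds almost everywhere, by Kingman's theorem for $\Theta^{-1}$. The second one holds almost everywhere along a subsequence.\\

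\underline{Step 2: all the concentration points follow the chain.}
The function $D(\omega)=\max\{d(0,x),\ x\in Z_U(0)\}$ is finite and Borel. By Lemma \ref{chain}, the Hausdorff distance between $Z_U(0)$ and $Z_U(1)$ is at most $R$, so $|D\circ\Theta-D|\leq2R$. By Birkhoff's theorem applied to $D\circ\Theta^{\pm1}-D$, the sequences $D\circ\Theta^{\pm m}/m$ converge almost everywhere. They converge to zero in measure, since $D\circ\Theta^{\pm m}$ has the same law as $D$. Hence, almost everywhere,
\begin{equation}\label{follow}
\max_{x\in Z_U(j)}d(x_j,x)=D(\Theta^j\omega)=o(|j|)\qquad\mbox{as }|j|\to\infty.
\end{equation}

\underline{Step 3: the chain follows a geodesic.}
Fix $\omega$ such that $v=v(\omega)>0$ and all these almost everywhere statements hold. We have $d(0,x_j)=v|j|+o(|j|)$ and $d(x_j,x_{j+1})\leq R$. By (\ref{cos}), the angle at $0$ between $x_j$ and $x_{j+1}$ is at most $e^{-v|j|+o(|j|)}$. So the direction of $x_j$ converges as $j\to\pm\infty$, with an error satisfying the same bound. Let $\gamma_\pm$ be the geodesic rays from $0$ in the two limit directions. Using (\ref{cos}) again,
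$$d\big(x_{\pm m},\gamma_\pm(vm)\big)=o(m).$$
The two rays are distinct, since $d(x_{-m},x_m)/2m\to v>0$ along a subsequence. Let $\gamma$ be the geodesic joining their end points at infinity, oriented so that $d(\gamma(\pm\tau),\gamma_\pm(\tau))$ is bounded for $\tau\geq0$.

By (\ref{follow}), and by Lemma \ref{chain} for noninteger times,
$$Z_U(t)\subset B\big(\gamma(vt),o(|t|)\big)\qquad\mbox{as }|t|\to\infty.$$
In view of (\ref{outside}), where $\eta'$ is arbitrary, $U$ satisfies (\ref{hyp}). So $U=0$ by Theorem \ref{rigid}. This contradicts $0\in Z_U(0)$.
\end{proof}

\subsection{Proof of Theorem \ref{main} i)}

Let $T_1=T(\eta)$. By Lemma \ref{chain}, the sets $Z_u(t)$, $t\geq T_1$, are either all empty or all nonempty. In the first case we take $X(t)=\{0\}$, and (\ref{conc}) follows from (\ref{outside}).

In the second case we take for $X(t)$, $t\geq T_1$, a maximal $2$-separated subset of $Z_u(t)$. The unit balls centered on $X(t)$ are disjoint, so by the Sobolev inequality $X(t)$ has at most $CM^2/\eta^2$ points. Also $d_H(X(t),Z_u(t))\leq2$, and (\ref{conc}) follows again from (\ref{outside}).

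To prove (\ref{speed}), fix $\delta>0$ and let $m$ be given by Proposition \ref{drift}. We claim that, for $t$ large enough, all points $x_j\in Z_u(t+j)$, $0\leq j\leq m$, with $d(x_j,x_{j+1})\leq R$ satisfy
\begin{equation}\label{block}
d(x_0,x_m)<\delta m.
\end{equation}
Otherwise there are counterexamples $(x_j^l)$ at times $t_l\to\infty$. By Lemma \ref{chain} they extend to all integers $j$ with $t_l+j\geq T_1$. Choose isometries $g_j^l$ with $g^l_j0=x^l_j$. By Lemma \ref{comp} and a diagonal extraction, the pairs
$$\big(u(t_l+\cdot\,,g_0^l\,\cdot),\ ((g_0^l)^{-1}g_j^l)_j\big)$$
converge to an element of $\CC$ on which $d_m\geq\delta m$. This is impossible.

By Lemma \ref{chain}, every point of $Z_u(t)$ is joined to a point of $Z_u(t+\tau)$, and conversely, by a chain made of unit time steps and at most one shorter step. Applying (\ref{block}) to blocks of $m$ steps, we get
$$d_H\big(X(t),X(t+\tau)\big)\leq\delta\tau+mR+4$$
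for $t$ large and all $\tau\geq0$. Since $\delta$ is arbitrary, (\ref{speed}) follows.\qed

\medskip
Let $E_\delta(t)=\{x,\ d(0,x)\geq\delta t\}$. From (\ref{conc}) and (\ref{speed}) we deduce that
\begin{equation}\label{extq}
\lim_{t\to\infty}\|u(t)\|_{L^q(E_\delta(t))}=0\qquad\mbox{for every }\delta>0.
\end{equation}

\subsection{Proof of Corollary \ref{cor}}

The solution is bounded in $H^1$. By conservation of mass, the closure of $\{u(t,g(t)\,\cdot)\}$ does not contain zero. By compactness there are $R_1,c>0$ such that $\|u(t)\|_{L^q(B(g(t)0,R_1))}\geq c$ for all $t$. Then (\ref{extq}) gives $d(0,g(t)0)=o(t)$. For a translation or a screw motion of speed $v\neq0$ we have $d(0,g(t)0)\geq|v|t$, whence the last assertion.\qed

\section{Scattering in the exterior region}

We now prove Theorem \ref{main} ii). We write $F(s)$ for $F(u(s))$ and set
$$w(t)=u(t)-S(t)u_+,\qquad h(t)=S(-t)w(t).$$
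Then $h(t)$ tends weakly to zero in $H^1$, and $h(t')-h(t)=i\int_t^{t'}S(-s)F(s)\,ds$.

\subsection{The nonlinear term in the exterior region}

\begin{lemma}\label{extF}
For every $\delta>0$, the function $1_{E_\delta(t)}F(t)$ belongs to $L^2([0,\infty);L^{q'})$.
\end{lemma}

\begin{proof}
The function $\varphi(t,x)=\min(0,\,d(0,x)-\delta t)$ is $1$-Lipschitz in $x$ and nonincreasing in $t$. Let $Y(t)=\|e^{a\varphi(t)}u(t)\|_q$. By (\ref{extq}) there is $T$ such that $\|u(s)\|_{L^q(E_{\delta/2}(s))}\leq\eps_0$ for $s\geq T$. Outside $E_{\delta/2}(s)$ we have $\varphi(s)\leq-\delta s/2$. Duhamel's formula and (\ref{weighted}) give, for $t\geq T$,
$$Y(t)\leq\|S(t-T)u(T)\|_q+\int_T^tK(t-s)\big(\eps_0^{p-1}Y(s)+Ce^{-a\delta s/2}\big)\,ds.$$
The first term is square integrable by the Strichartz estimate. Young's inequality on $[T,T']$ then bounds $\|Y\|_{L^2(T,T')}$ independently of $T'$. Finally $\|1_{E_\delta(t)}F(t)\|_{q'}\leq Y(t)^p\leq CY(t)$.
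\end{proof}

\subsection{Correlations in time}

\begin{lemma}\label{corr}
We have
\begin{equation}\label{corr1}
\limsup_{t\to\infty}|\langle Lh(t),h(t+\tau)\rangle|\leq C(1+\tau)^{-1/2}\qquad\mbox{for }\tau\geq0,
\end{equation}
and
\begin{equation}\label{tight}
\epsilon(\Lambda):=\limsup_{t\to\infty}\|(1-P_\Lambda)w(t)\|_{H^1}\longrightarrow0\qquad\mbox{as }\Lambda\to\infty.
\end{equation}
\end{lemma}

\begin{proof}
Let $B=L$, or $B=B_N:=L^2(N+L)^{-1}$ with $N$ large. In both cases $0\leq B\leq L$. For $\tau>0$ and $t'>t+\tau$,
$$\big\langle B(h(t)-h(0)),\,h(t')-h(t+\tau)\big\rangle=\int_0^t\!\int_{t+\tau}^{t'}\langle BS(s'-s)F(s),F(s')\rangle\,ds'\,ds.$$
This is justified by inserting $e^{\eps\Delta}$, letting $\eps\to0$ and using (\ref{deriv}). We let $t'\to\infty$ and then $t\to\infty$. Since $h$ tends weakly to zero,
$$\limsup_{t\to\infty}|\langle Bh(t),h(t+\tau)\rangle|\leq C\int_\tau^\infty\sigma\,\|BS(\sigma)\|_{L^{q'}\to L^q}\,d\sigma.$$
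For $B=L$ and $\tau\geq1$, (\ref{deriv}) gives (\ref{corr1}). For $\tau\leq1$, (\ref{corr1}) follows from the bound in $H^1$.

The heat flow is a contraction on $L^q$, so $\|(N+L)^{-1}\|_{L^q\to L^q}\leq(N-\rho^2)^{-1}$. For $B=B_N$ the right-hand side above is therefore at most $C_\tau/N$.

On the other hand, the local theory in $H^1$ (\cite{AP}, \cite{BD}) bounds $u$ in $L^{2/\alpha}([t,t+1];W^{1,q})$, uniformly in $t$. We have $\|F(u)\|_{W^{1,q'}}\leq C\|u\|_q^{p-1}\|u\|_{W^{1,q}}$. The Strichartz estimate and H\"older's inequality in time give
$$\|h(t+\tau)-h(t)\|_{H^1}\leq C\tau^{1-\alpha}\qquad\mbox{for }0\leq\tau\leq1.$$
Consequently
$$\limsup_{t\to\infty}\langle B_Nw(t),w(t)\rangle\leq C\tau^{1-\alpha}+C_\tau/N.$$
We let $N\to\infty$ and then $\tau\to0$. Since $(1+L)(1-P_\Lambda)^2\leq4B_N$ for $N=\Lambda^2\geq1$, we obtain (\ref{tight}).
\end{proof}

\subsection{Proof of Theorem \ref{main} ii)}

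Fix $\delta>0$, and write $F=F_{in}+F_{ex}$ with $F_{ex}(s)=1_{E_{\delta/4}(s)}F(s)$. For $s\leq2t$, the support of $F_{in}(s)$ is at distance at least $\delta t/2$ from $E_\delta(t)$. Let $0<\eps\leq\delta/64$ and $\Lambda\geq1+2\eps$. We estimate $w(t)$ in $L^2(E_\delta(t))$ in three ranges of frequencies.\\

\underline{Low frequencies.}
By Lemma \ref{extF} and the Strichartz estimate,
$$h_\infty=h(0)+i\int_0^\infty S(-s)F_{ex}(s)\,ds$$
converges in $L^2$. Thus, in $L^2$,
$$P_\eps w(t)=S(t)P_\eps h_\infty+o(1)+i\int_0^tP_\eps S(t-s)F_{in}(s)\,ds.$$
By (\ref{offdiag}) with $D=\delta t/2$, the last term is $O(t^{-1})$ in $L^2(E_\delta(t))$.\\

\underline{Intermediate frequencies.}
For $T\geq1$ let $h_T(t)=\frac1T\int_0^Th(t+\tau)\,d\tau$. By (\ref{corr1}) and Fatou's lemma,
$$\limsup_{t\to\infty}\|L^{1/2}h_T(t)\|_2^2\leq\frac C{T^2}\int_0^T\!\!\int_0^T\frac{d\tau\,d\tau'}{(1+|\tau-\tau'|)^{1/2}}\leq CT^{-1/2}.$$
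Moreover
$$w(t)=S(t)h_T(t)-i\int_t^{t+T}\Big(1-\frac{s-t}T\Big)S(t-s)F(s)\,ds.$$
We apply $P_\Lambda-P_\eps$ to this identity. The upper limit of the $L^2$ norm of the first term is at most $C\eps^{-1}T^{-1/4}$. In the integral, the contribution of $F_{ex}$ tends to zero in $L^2$, since $\|F_{ex}(s)\|_{q'}\to0$ by (\ref{extq}). The contribution of $F_{in}$ tends to zero in $L^2(E_\delta(t))$ by (\ref{offdiag}).\\

\underline{High frequencies.}
We have $\|(1-P_\Lambda)w(t)\|_2\leq C\Lambda^{-1}$.\\

Altogether,
$$\limsup_{t\to\infty}\|w(t)\|_{L^2(E_\delta(t))}\leq\|P_\eps h_\infty\|_2+C\eps^{-1}T^{-1/4}+C\Lambda^{-1}.$$
We let $T,\Lambda\to\infty$ and then $\eps\to0$. Since $0$ is not an eigenvalue of $L$, the left-hand side is zero.

To pass to $H^1$, let $\chi_t$ be supported in $E_\delta(t)$ and equal to $1$ on $E_{2\delta}(t)$, with $\chi_t$, $\nabla\chi_t$ and $\Delta\chi_t$ uniformly bounded for large $t$. We have just proved that $\|\chi_tw(t)\|_2\to0$. Hence, for $\Lambda\geq1$,
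$$\limsup_{t\to\infty}\|\chi_tP_\Lambda w(t)\|_2\leq C\Lambda^{-1}\epsilon(\Lambda),\qquad\|(1-\Delta)\chi_tP_\Lambda w(t)\|_2\leq C\Lambda.$$
By interpolation,
$$\limsup_{t\to\infty}\|\chi_tw(t)\|_{H^1}\leq C\epsilon(\Lambda)^{1/2}+C\epsilon(\Lambda),$$
which tends to zero as $\Lambda\to\infty$ by (\ref{tight}). Since $\delta$ is arbitrary, Theorem \ref{main} is proved.\qed

\section{Appendix A}

We prove here Proposition \ref{lin}. By conjugation we may assume $t>0$. In this appendix $r$ denotes the distance between two points.\\

\underline{The kernel.}
Let $\mathcal D=(\sinh r)^{-1}\partial_r$ and $\psi_m(t,r)=t^{-1/2}\,\mathcal D^me^{ir^2/4t}$. According to \cite{Ba} (see also \cite{AP}, Section 3), the kernel of $S(t)$ is
$$s_t(r)=c\,\psi_{\frac{n-1}2}(t,r)\quad(n\mbox{ odd}),\qquad
s_t(r)=c\int_r^\infty\frac{\psi_{\frac n2}(t,s)\,\sinh s}{\sqrt{\cosh s-\cosh r}}\,ds\quad(n\mbox{ even}).$$
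Moreover (\cite{Ba}, Proposition 4.1),
$$\psi_m(t,r)=e^{ir^2/4t}\sum_{l=1}^mt^{-l-\frac12}f_l(r),\qquad|f_l(r)|\leq C(1+r)^me^{-mr}.$$
Each derivative in $t$ produces a factor $O(t^{-1}(1+r^2/t))$. For even $n$ we use in addition
$$\frac{\sinh s}{\sqrt{\cosh s-\cosh r}}\leq Ce^{s/2}\big(1+(s-r)^{-1/2}\big),$$
which follows from $\cosh s-\cosh r=2\sinh\frac{s+r}2\sinh\frac{s-r}2$. We obtain in all dimensions, for every $j\geq0$ and some $N_j$,
\begin{equation}\label{ker}
|\partial_t^js_t(r)|\leq C_j\,t^{-\frac32-j}(1+t^{-N_j})(1+r)^{N_j}e^{-\rho r}.
\end{equation}
For $t\leq1$ we shall also use the sharp bound (\cite{Ba}, and \cite{AP}, Proposition 3.1)
\begin{equation}\label{ker0}
|s_t(r)|\leq Ct^{-n/2}(1+r)^\rho e^{-\rho r}.
\end{equation}

\underline{Proof of i) and ii).}
The kernel $e^{-\sigma r}$ defines a bounded operator on $L^2$ if $\operatorname{Re}\sigma>\rho$. This is Schur's test with the ground spherical function, which is positive and $O((1+r)e^{-\rho r})$. The same kernel maps $L^1$ to $L^\infty$ if $\operatorname{Re}\sigma=0$. By Stein's interpolation theorem, it maps $L^{q'}$ to $L^q$ for every $\sigma>2\rho/q$. Since $q>2$, (\ref{ker}) gives ii).

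Let $a=\rho(\frac12-\frac1q)$. The kernel of $e^{a\varphi}S(t)e^{-a\varphi}$ is bounded by $e^{ar}|s_t(r)|$, and $\rho-a>2\rho/q$. So (\ref{ker}) gives (\ref{weighted}) for $t\geq1$.

For $t\leq1$, consider the analytic family $e^{\zeta\rho\varphi/2}S(t)e^{-\zeta\rho\varphi/2}$. It is unitary on $L^2$ when $\operatorname{Re}\zeta=0$. By (\ref{ker0}) it maps $L^1$ to $L^\infty$ with norm $O(t^{-n/2})$ when $\operatorname{Re}\zeta=1$. Interpolation at $\zeta=1-\frac2q$ gives (\ref{weighted}).\\

\underline{Proof of iii).}
We use the finite speed of propagation of the wave equation, as in \cite{CGT}. Let $g(\lambda)=\beta(\lambda/\Lambda)e^{-it\lambda^2}$. Since $g$ is even,
$$P_\Lambda S(t)=g(\sqrt L)=\frac1{\sqrt{2\pi}}\int_\RR\widehat g(s)\cos(s\sqrt L)\,ds,$$
and $1_E\cos(s\sqrt L)1_{E'}=0$ for $|s|<D$. We can therefore replace $g$ by the function $g_1$ defined by $\widehat{g_1}(s)=(1-\beta(4s/D))\,\widehat g(s)$.

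If $|s|\geq D/4$ and $|\lambda|\leq2\Lambda$, the assumption on $t$ gives $|s+2t\lambda|\geq|s|/2$ and $t\leq C_\Lambda|s|$. Three integrations by parts in $\lambda$ yield
$$|\widehat g(s)|+|\widehat g\,'(s)|\leq C_\Lambda|s|^{-3}.$$
Hence $(1+|\lambda|)|g_1(\lambda)|\leq C_\Lambda D^{-2}$, and $g_1(\sqrt L)$ maps $H^{-1}$ to $L^2$ with norm at most $C_\Lambda D^{-2}$. As $L^{q'}\subset H^{-1}$, this proves (\ref{offdiag}).\qed

\end{document}
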